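\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hmargin=2.5cm,vmargin=3.5cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rmk}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Ci}{\mathcal{C}^{\infty}}
\newcommand{\Cm}{\mathcal{C}^{\mathcal{M}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sn}{\mathsf{n}}
\renewcommand{\Re}{\mathrm{Re}\,}

\title[Approximate complex structures and boundary coordinates]
{Approximate complex structures, the Newlander-Nirenberg problem at the boundary and Denjoy-Carleman embeddings}
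\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an integrable almost complex structure on a manifold with boundary has holomorphic coordinates, smooth up to the boundary, near every point where the Levi form has at least two negative eigenvalues. If the structure belongs to a regular Denjoy-Carleman class $\Cm$ of moderate growth, quasianalytic or not, then the coordinates can be taken in the same class, and this is also true at strictly pseudoconvex points. With exactly one negative eigenvalue there are counterexamples in every such class. We also prove that a CR structure of hypersurface type and of class $\Cm$ has local embeddings of class $\Cm$ if its Levi form is definite of rank at least two, or has at least two eigenvalues of each sign. Finally, we lower from three to two the number of eigenvalues in Catlin's extension theorem.
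\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a manifold with boundary of real dimension $2n$ and let $L_1,\dots,L_n$ be complex vector fields near a point $p\in\partial X$, smooth up to the boundary, which together with their conjugates form a frame. Suppose that the almost complex structure $\V$ that they span is integrable, that is, $[\V,\V]\subset\V$. The Newlander-Nirenberg problem at the boundary asks for functions $Z_1,\dots,Z_n$ near $p$, as regular up to $\partial X$ as the structure, such that
\begin{equation}\label{eq:problem}
L_jZ_k=0,\qquad dZ_1\wedge\dots\wedge dZ_n(p)\neq0 .
\end{equation}
The local embedding problem is the corresponding question for a CR structure of hypersurface type on a manifold of dimension $2n-1$. The answers depend on the Levi form, whose sign we fix so that it is positive for a ball.

At interior points \eqref{eq:problem} was solved by A. Newlander and L. Nirenberg in \cite{NN}. It was solved at strictly pseudoconvex boundary points by N. Hanges and H. Jacobowitz in \cite{HJ}, and for pseudoconvex boundaries by D. Catlin in \cite{Ca88}. C. D. Hill showed in \cite{Hi} that it may have no solution if the Levi form has exactly one negative eigenvalue. For CR structures, counterexamples are due to L. Nirenberg \cite{Ni} and to H. Jacobowitz and F. Treves \cite{JT}. Strictly pseudoconvex CR structures of dimension at least seven were embedded by M. Kuranishi \cite{Ku}, T. Akahori \cite{Ak} and S. M. Webster \cite{We}; see \cite{GW} for finite smoothness and \cite{Cho} for a degenerate case. In \cite{Ca94} Catlin proved that a CR structure with three positive Levi eigenvalues extends to an integrable structure on one side. Applied to the outer side of $\partial X$, this covers boundary points with three negative eigenvalues. For small perturbations of a compact domain there are global theorems of R. Hamilton \cite{Ha} and of X. Gong and Z. Shi \cite{GS}. These results leave open the local problem with two negative eigenvalues. The obstacle is the lack of local homotopy formulas with good estimates in the borderline degree; see \cite{NR} and the introduction of \cite{GS}. Furthermore, we know of no version of these boundary and embedding theorems in a class between the real-analytic and the smooth functions, even a Gevrey class.

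Here we treat both questions. We solve \eqref{eq:problem} when there are two negative eigenvalues, with no hypothesis on the others. At such points, and at strictly pseudoconvex points, we solve it with no loss of regularity in each regular Denjoy-Carleman class of moderate growth (Theorem \ref{thm:NN}). Hill's phenomenon occurs in all these classes (Proposition \ref{prop:example}). So for $n\geq3$ and nondegenerate Levi forms the answer is complete: every structure of a given signature has boundary coordinates in its own class if and only if the number of negative eigenvalues is not one. We also obtain the Denjoy-Carleman embedding theorem for CR structures (Theorem \ref{thm:CR}) and Catlin's extension theorem with two eigenvalues (Theorem \ref{thm:extension}). No smooth CR embedding theorem is used. We do not decide whether moderate growth can be dropped.

In a quasianalytic class there are no cutoff functions, and a structure need not extend across the boundary within the class. We follow the way out found by N. Braun Rodrigues and A. V. da Silva Jr. \cite{BS}, who adapted a construction of E. M. Dyn'kin \cite{Dy} to vector fields. One truncates a formal solution at an order that depends on the distance $|t|$ to the initial hypersurface. The result is merely smooth, but its error is bounded by $Ch(Q|t|)$, where $h$ is a function that determines the class. We use this idea twice. It gives us an almost complex structure whose Nijenhuis tensor is $O(h(Q|t|))$. Then, since $-\log h(t)$ is a convex function of $-\log t$, the same bound serves as a Carleman weight, and we correct the structure to an integrable one by terms that are equally flat. The corrections lie outside the class, but they are too small to affect the regularity on the hypersurface.

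The plan of correcting a formal extension is that of \cite{Ca94}. What allows two eigenvalues is a linear problem with two weights, Proposition \ref{prop:two}: the correction is estimated with the present weight, and the remaining error with a larger one. The iteration does not make the error tend to zero everywhere. It keeps it bounded while the weight tends to infinity near $p$. The basic estimate is of the type introduced by L. H\"ormander \cite{Ho}, with a twist as in \cite{DF}.

Section \ref{sec:DC} contains what we need about Denjoy-Carleman classes. In Section \ref{sec:est} we prove the weighted estimates, and in Section \ref{sec:iter} we use them to correct approximate structures, Theorem \ref{thm:correction}. The main results are deduced in Section \ref{sec:appl}.

\section{Denjoy-Carleman classes}\label{sec:DC}

Let $\M=(k!\,m_k)_{k\geq0}$ be a sequence of positive numbers. We call $\M$ a \emph{weight sequence} if it satisfies a), b) and c) below, and we say that it has \emph{moderate growth} if it also satisfies d):
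\begin{enumerate}
\item[a)] $m_0=m_1=1$;
\item[b)] the quotients $\mu_k=m_k/m_{k-1}$ are nondecreasing;
\item[c)] $\mu_k\to\infty$;
\item[d)] $m_{k+l}\leq C^{k+l}m_km_l$ for some $C$.
\end{enumerate}
We put $\mu_0=1$. Sequences of moderate growth are regular in the sense of \cite{Dy,BS}. A smooth function on an open set, or on a relatively open subset of a closed half-space, is of class $\Cm$ if locally $|\partial^\gamma f|\leq C^{|\gamma|+1}\gamma!\,m_{|\gamma|}$. These functions form an algebra that contains the reciprocals of its nonvanishing elements. The Gevrey sequences $\mu_k=k^a$, $a>0$, and the quasianalytic sequence $\mu_k=\log(e+k-1)$ have moderate growth. Set
\[
h(r)=\inf_{k\geq0}m_kr^k=\prod_{k\geq1}\min(1,\mu_kr),\qquad r\geq0 .
\]
Condition d) gives $h(r)\leq h(Cr)^2$. Thus, under d), for all $\theta>0$ and $a\geq0$ there are $C,Q$ with
\begin{equation}\label{eq:h}
r^{-a}h(r)^\theta\leq Ch(Qr),\qquad r>0 .
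\end{equation}

We fix two smooth nondecreasing functions on $\R$. The first, $\vartheta$, is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. The second, $\kappa$, is convex, is $0$ on $(-\infty,0]$ and equals $y-1/2$ for $y\geq1$. Note that $y_+-1\leq\kappa(y)\leq y_+$. Statements about functions in this section are local near a given point.

\begin{defn}
Let $S$ be a closed subset of a Euclidean space. A function $f$ is \emph{$\M$-flat on $S$} if $|f(y)|\leq Ch(Q\operatorname{dist}(y,S))$ for some $C,Q$. A smooth function $f$ is \emph{of class $\Cm$ along $S$} if for some $C$
\begin{equation}\label{eq:along}
\Big|f(y)-\sum_{|\gamma|<l}\frac{\partial^\gamma f(x)}{\gamma!}(y-x)^\gamma\Big|\leq C^{l+1}m_l|y-x|^l,\qquad x\in S,\quad l\geq0,
\end{equation}
where $y$ ranges over a full neighborhood.
\end{defn}

\begin{rmk}\label{rmk:flat}
Since $m_km_l\leq m_{k+l}$, the functions of class $\Cm$ along $S$ form an algebra. If such a function vanishes to infinite order on $S$, then it is $\M$-flat on $S$. By Taylor's formula, any smooth function that vanishes to infinite order on $S$ is $\M$-flat on $S$ for some weight sequence $\M$, which may fail d).
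\end{rmk}

The next lemma is the truncation procedure of \cite{Dy,BS}, in the form that we need.

\begin{lem}\label{lem:trunc}
Let $\M$ have moderate growth.
\begin{enumerate}
\item Suppose that $|\partial^\gamma a_k(x)|\leq C^{1+k+|\gamma|}\gamma!\,m_{k+|\gamma|}$ for all $k,\gamma$. Then there is a smooth function $\tilde a(x,s)$, with Taylor series $\sum a_k(x)s^k$ at $s=0$, such that $\tilde a$ and $\nabla\tilde a$ are of class $\Cm$ along $\{s=0\}$.
\item Every function of class $\Cm$ on $\{s\leq0\}$ has a smooth extension $\tilde a$ such that $\tilde a$ and $\nabla\tilde a$ are of class $\Cm$ along $\{s\leq0\}$.
\end{enumerate}
\end{lem}

\begin{proof}
By d) we have $|\partial^\gamma a_k|\leq C_\gamma C_0^km_k$. Put $R=4C_0$ and
\[
\tilde a(x,s)=\sum_{k\geq0}a_k(x)s^k\big(1-\vartheta(R\mu_k|s|)\big).
\]
Subtract $\sum_{k<l}a_ks^k$. In the difference, a term with $k\geq l$ is supported where $R\mu_k|s|\leq2$, and a term with $k<l$ where $R\mu_k|s|\geq1$. In both cases b) gives $C_0^km_k|s|^k\leq2^{-k}m_l(R|s|)^l$. Applying $\partial_s^i$ costs a factor $C_i((k+1)/|s|)^i$. Hence
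\[
\Big|\partial_x^\gamma\partial_s^i\Big(\tilde a-\sum_{k<l}a_ks^k\Big)\Big|\leq C_{\gamma,i}\,m_lR^l|s|^{l-i}.
\]
So $\tilde a$ is smooth and has the required series. Expanding each $a_k$, $k<l$, with a remainder of order $l-k$, we get \eqref{eq:along} for $\tilde a$. The same argument applies to $\nabla\tilde a$, since $m_{l+1}\leq C^{l+1}m_l$.

For (2), use (1) on $s>0$, with $a_k=\partial_s^ka(\cdot,0)/k!$. We only have to check \eqref{eq:along} when its two points $x,y$ lie on opposite sides of the hyperplane. Let $x'$ be the point where the segment $[x,y]$ meets it. The estimate holds at $x'$ by (1). By Taylor's formula on $[x,x']$, the Taylor polynomials at $x$ and at $x'$ differ at $y$ by at most $C^{l+1}m_l\sum_i\binom li|x'-x|^{l-i}|y-x'|^i=C^{l+1}m_l|y-x|^l$.
\end{proof}

\begin{prop}\label{prop:reg}
Let $\M$ have moderate growth. Let $L_1,\dots,L_n$ be smooth vector fields in $\R^{2n}$ which together with their conjugates form a frame, and whose coefficients are of class $\Cm$ along $S$. If $Z$ is smooth and every $L_jZ$ is $\M$-flat on $S$, then $|\partial^\gamma Z|\leq C^{|\gamma|+1}\gamma!\,m_{|\gamma|}$ on $S$.
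\end{prop}

\begin{proof}
Fix $x\in S$ and a small $r>0$. The constants will not depend on them. By \eqref{eq:along} and polarization, the homogeneous Taylor term of degree $k$ of a coefficient at $x$ is bounded by $C_0^{k+1}m_k|y-x|^k$ for complex $y$. Choose $l$ with $m_l(2C_0r)^l=h(2C_0r)$, so that $m_k(2C_0r)^k\leq1$ for $k\leq l$. Let $L_j^r$ be obtained by keeping the terms of degree less than $l$. Its coefficients are bounded on the complex ball of center $x$ and radius $r$. On the real ball $B_r$ they differ from those of $L_j$ by $O(h(Qr))$. In particular $L_j^rZ=O(h(Qr))$ on $B_r$.

Comparison with constant coefficients gives $\|\nabla w\|^2\leq C\sum\|L_j^rw\|^2$ for $w\in H_0^1(B_r)$. Let $w\in H^1_0(B_r)$ minimize $\sum\|L_j^r(Z-w)\|^2$ and put $Z_r=Z-w$. Then the root mean square of $w$ on $B_r$ is $O(h(Qr))$, and
\[
\sum_j(L_j^r)^*L_j^rZ_r=0 .
\]
After rescaling to the unit ball this equation is uniformly elliptic, and its coefficients are holomorphic and bounded on a fixed complex ball. By the interior estimates for analytic elliptic equations \cite{MN}, a solution extends holomorphically to a fixed smaller complex ball, where it is bounded by a constant times its $L^2$ norm. So $Z_r$ is holomorphic and bounded on the complex ball of radius $cr$.

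The difference $Z_r-Z_{r/2}$ has root mean square $O(h(Qr))$ on $B_{r/2}$. By interpolation and the two-constants theorem it is $O(h(Qr)^\theta)$ on the complex ball of radius $c'r$, for some $c',\theta>0$. Cauchy's inequalities and \eqref{eq:h} give
\[
|\partial^\gamma(Z_r-Z_{r/2})(x)|\leq C^{|\gamma|+1}\gamma!\,r^{1-|\gamma|}h(Q'r)\leq C_1^{|\gamma|+1}\gamma!\,m_{|\gamma|}\,r .
\]
After rescaling, $w$ is bounded in every $C^k$ norm near the center and is $O(r^\infty)$ in $L^2$. Hence $\partial^\gamma Z_r(x)\to\partial^\gamma Z(x)$ as $r\to0$. It remains to sum over $r=2^{-\nu}r_0$ and to apply Cauchy's inequalities to $Z_{r_0}$.
\end{proof}

To use $h$ as a weight we need a smooth substitute for $-\log h$.

\begin{lem}\label{lem:F}
Let $\M$ be a weight sequence and let $Q,t_0>0$. There is a smooth, convex, nondecreasing $G\geq0$ such that $F(t)=G(\log(1/t))$ vanishes for $t\geq t_0$ and
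\[
h(Qt)\leq e^{-3F(t)}\leq Ch(eQt),\qquad |G^{(i)}|\leq C_i(1+G)^{4i},\quad i\geq1 .
\]
The constants $C_i$ do not depend on $\M$, $Q$ or $t_0$.
\end{lem}

\begin{proof}
Put $y_k=\log\max(Q\mu_k,1/t_0)+1-k^{-1/2}$ and
\[
G(y)=\frac13\sum_{k\geq1}k^{-2}\kappa\big(k^2(y-y_k)\big).
\]
Then $\sum(y-y_k)_+-2\leq3G(y)\leq\sum(y-y_k)_+$. The product formula for $h$ gives the first assertion, because $Q\mu_k<1/t_0$ for only finitely many $k$. If exactly $\nu$ of the $y_k$ are less than $y$, then $|G^{(i)}(y)|\leq C_i\nu^{2i}$. For $k\leq\nu/4$ we have $y-y_k\geq y_\nu-y_k\geq\nu^{-1/2}$. Hence $\nu\leq C(1+G(y))^2$, with an absolute constant.
\end{proof}

\section{Weighted estimates}\label{sec:est}

Let $\B$ be the unit ball of $\C^n$ and write $\partial_k=\partial/\partial z_k$. We consider almost complex structures on $\overline\B$ spanned by
\[
L_j=\frac{\partial}{\partial\bar z_j}+\sum_kA_j^k\partial_k,\qquad A\in\Ci(\overline\B),\quad\|A\|_{C^2}\leq\eps_0,
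\]
with $\eps_0$ small. A $q$-form is a sum $\sum_{|J|=q}f_J\,d\bar z_J$, and the $d\bar z_J$ are taken orthonormal. Put
\[
A^k=\sum_jA_j^kd\bar z_j,\qquad Df=\sum_jd\bar z_j\wedge L_jf,\qquad N^k=DA^k=\sum_{i<j}N_{ij}^k\,d\bar z_i\wedge d\bar z_j .
\]
Then $[L_i,L_j]=\sum_kN_{ij}^k\partial_k$, so $N=N(A)$ represents the Nijenhuis tensor, and $D^2f=\sum_kN^k\wedge\partial_kf$. On $\C^n$-valued forms we also use
\[
(\D f)^i=Df^i-\sum_k\partial_kA^i\wedge f^k .
\]
If $f$ is identified with $\sum f^k\partial_k$, this is $\sum_jd\bar z_j\wedge[L_j,f]$. The Jacobi identity and a direct computation give, for $1$-forms $U$,
\begin{gather}
\D^2f=\sum_k\big(N^k\wedge\partial_kf-\partial_kN\wedge f^k\big),\qquad \D N=0,\label{eq:D2}\\
N(A-U)=N-\D U+\sum_kU^k\wedge\partial_kU.\label{eq:var}
\end{gather}
Norms without subscript and adjoints marked with a star refer to Lebesgue measure. For $A=0$ we have $(D+D^*)^2=-\Delta/4$. So, for small $\eps_0$, compactly supported forms of mixed degree satisfy
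\begin{equation}\label{eq:garding}
\|\nabla f\|\leq C\|(D+D^*)f\|+C\|f\| .
\end{equation}

Let $e_j$ denote exterior multiplication by $d\bar z_j$. Write $[L_k,\bar L_j]=\sum_i(a_{jki}L_i+a'_{jki}\bar L_i)$. For a real function $\psi$ and a form $v$ define
\[
H_{jk}=\bar L_jL_k+L_k\bar L_j+\sum_i(a_{jki}L_i-a'_{jki}\bar L_i),\qquad H(\psi;v)=\Re\sum_{j,k}(H_{jk}\psi)\langle e_kv,e_jv\rangle .
\]
The chain rule reads
\begin{equation}\label{eq:chain}
H\big(G(\psi_1,\dots,\psi_\nu);v\big)=\sum_iG_i\,H(\psi_i;v)+2\sum_{i,k}G_{ik}\,\Re\langle D\psi_i\wedge v,D\psi_k\wedge v\rangle ,
\end{equation}
and the last sum is nonnegative if $G$ is convex.

\begin{lem}\label{lem:BK}
If $\psi$ is smooth and real and $v$ is a compactly supported smooth form, then
\[
\int H(\psi;v)\leq\|e^{\psi}D(e^{-\psi}v)\|^2+\|e^{-\psi}D^*(e^{\psi}v)\|^2+C\|v\|^2,
\]
with $C$ independent of $\psi$.
\end{lem}

\begin{proof}
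Put $P_j=L_j-L_j\psi$. Then $P_j^*=-\bar L_j-\bar L_j\psi-c_j$, where $c_j$, like $a_{jki}$ and $a'_{jki}$, is $O(\eps_0)$ in $C^1$. Since $e_ke_j^*+e_j^*e_k=\delta_{jk}$, the first two terms on the right add up to
\[
\sum_j\|P_j^*v\|^2+\sum_{j,k}\big([P_j^*,P_k]e_kv,e_jv\big).
\]
Moreover $[P_j^*,P_k]=H_{jk}\psi+\sum_i(a_{jki}P_i-a'_{jki}P_i^*)+O(\eps_0)$. After the terms with $P_i$ are integrated by parts, the middle sum contributes at most $C\|v\|(\|v\|+\sum\|P_i^*v\|)$. This is bounded by $\sum\|P_i^*v\|^2+C\|v\|^2$.
\end{proof}

\begin{defn}
A real function $\psi\in\Ci(\overline\B)$ is \emph{$q$-positive} if, at every point, any $n-q$ eigenvalues of its complex Hessian have positive sum.
\end{defn}

If $A=0$ and the Hessian is diagonal with entries $\lambda_j$, then $H(\psi;v)=2\sum_J|v_J|^2\sum_{j\notin J}\lambda_j$. So a $q$-positive function satisfies $H(\psi;v)\geq c|v|^2$ in degrees at most $q$, once $\eps_0$ is small.

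Let $-t$ be $q$-positive, where $q<n$, and set
\[
b=1-|z|^2,\qquad\Omega=\{t>0,\ b>0\},\qquad\sigma=\frac{tb}{t+b}.
\]
Then $\sigma\leq\min(t,b)\leq1$, the gradient of $\sigma$ is bounded, and the functions $\vartheta(\nu\sigma)$ have compact support in $\Omega$ and gradients $O(1/\sigma)$, uniformly in $\nu$. As a function of $(t,b)$, $\sigma$ is concave and increasing, and its two partial derivatives have sum at least $1/2$. By \eqref{eq:chain}, in degrees at most $q$,
\begin{equation}\label{eq:logsigma}
H(-\sigma;v)\geq c|v|^2,\qquad H(-\log\sigma;v)\geq c\,\sigma^{-1}|v|^2+2\sigma^{-2}|D\sigma\wedge v|^2 .
\end{equation}
For a $k$-form $f$ and a real function $\Phi$ put
\[
\|f\|_\Phi^2=\int_\Omega\sigma^ke^{2\Phi}|f|^2 .
\]
We denote by $\delta_\Phi$ the formal adjoint of $\D$ for these norms, or that of $D$ on scalar forms. We call $\Phi=-K\log\sigma+\Psi$ \emph{admissible} if $\Psi\in\Ci(\Omega)$ and $H(\Psi;v)\geq0$ in degrees at most $q$.

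\begin{prop}\label{prop:basic}
There are $C,K_0$, depending only on $t$ and unchanged if a constant is added to $t$, with the following property. If $K\geq K_0$, $\Phi$ is admissible and $f$ is a smooth form on $\Omega$ of degree $k\leq q$ with $\|f\|_\Phi<\infty$, then
\begin{equation}\label{eq:basic}
\|f\|_\Phi+\|\sigma^{-1}D\sigma\wedge f\|_\Phi\leq CK^{-1/2}\big(\|\D f\|_\Phi+\|\delta_\Phi f\|_\Phi\big).
\end{equation}
The same holds for scalar forms and $D$.
\end{prop}

\begin{proof}
The operator $\D-D$ is bounded for these norms, so it suffices to treat $D$. We may assume that the right side is finite. For $s>0$ put
\[
\eta_s=\frac{\sigma}{\sigma+s},\qquad v=\eta_s\sigma^{(k+1)/2}e^\Phi f,\qquad\psi=\Phi+\frac{k-1}2\log\sigma-\log\eta_s .
\]
Then $e^\psi v=\sigma^ke^{2\Phi}f$ and $e^{-\psi}v=\eta_s^2\sigma f$. It follows that
\[
\|e^{-\psi}D^*(e^\psi v)\|\leq\|\delta_\Phi f\|_\Phi,\qquad\|e^\psi D(e^{-\psi}v)\|\leq\|Df\|_\Phi+3\|\sigma^{-1}D\sigma\wedge v\| .
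\]
The function $-\log\eta_s$ is convex and decreasing in $\sigma$. Hence $H(\psi;v)\geq\frac K2H(-\log\sigma;v)$ for $K\geq n$. Since $v/\sigma\in L^2$, we can apply Lemma \ref{lem:BK} to $\vartheta(\nu\sigma)v$ and let $\nu\to\infty$. With \eqref{eq:logsigma} we get
\[
\frac{cK}2\|\sigma^{-1/2}v\|^2+K\|\sigma^{-1}D\sigma\wedge v\|^2\leq2\|Df\|_\Phi^2+\|\delta_\Phi f\|_\Phi^2+18\|\sigma^{-1}D\sigma\wedge v\|^2+C\|v\|^2 .
\]
The last two terms are finite and are absorbed for large $K$. Now let $s\to0$.
\end{proof}

For the rest of this section $q=2$, and $K$ is so large that the constant in \eqref{eq:basic} is at most $1/4$. Let
\[
\Phi=-K\log\sigma+\Psi,\qquad\Phi'=-K\log\sigma+\Psi'
\]
be admissible, with $\Psi'-\Psi$ nonnegative and bounded. Suppose that
\begin{equation}\label{eq:small}
e^{\Psi'-\Psi}\big(|\nabla N|+(1+|\nabla\Psi|+|\nabla\Psi'|)|N|\big)\leq\eps\quad\text{on }\Omega .
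\end{equation}
The constants below depend only on $t$ and $K$. In particular they do not depend on $\sup(\Psi'-\Psi)$.

\begin{lem}\label{lem:R}
Every smooth $\C^n$-valued form $f$ on $\Omega$ satisfies
\[
\|\D^2f\|_{\Phi'}\leq C\eps\big(\|f\|_\Phi+\|\D f\|_\Phi+\|\delta_\Phi f\|_\Phi\big).
\]
\end{lem}

\begin{proof}
Let $k$ be the degree of $f$, let $W=\sigma^{k/2}e^\Phi$, and let $\zeta$ be $\sigma We^{\Psi'-\Psi}$ times a coefficient of $N$. By \eqref{eq:D2} and \eqref{eq:small} it suffices to bound $\|\zeta\nabla f\|$. We have
\[
|\nabla\zeta|+(\sigma^{-1}+|\nabla\Phi|)|\zeta|\leq C\eps W,\qquad |D^*f|\leq\sigma^{-1}|\delta_\Phi f|+C(\sigma^{-1}+|\nabla\Phi|)|f| .
\]
Apply \eqref{eq:garding} to $\vartheta(\nu\sigma)\zeta f$ and let $\nu\to\infty$.
\end{proof}

\begin{prop}\label{prop:two}
Suppose that \eqref{eq:small} holds with a sufficiently small $\eps=\eps(t,K)$. Let $\alpha$ be a smooth $\C^n$-valued $2$-form with $\|\alpha\|_\Phi+\|\D\alpha\|_{\Phi'}<\infty$. Then there are smooth forms $v,u,g$ on $\Omega$, of degrees $0,1,2$, such that
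\begin{gather}
\D u+g=\alpha,\qquad\delta_\Phi u=v,\qquad\delta_\Phi\big(e^{2(\Phi'-\Phi)}g\big)=\D v,\label{eq:system}\\
\|u\|_\Phi+\|v\|_\Phi+\|g\|_{\Phi'}\leq C\big(\|\alpha\|_\Phi+\|\D\alpha\|_{\Phi'}\big).\label{eq:two}
\end{gather}
\end{prop}

\begin{proof}
Complete the compactly supported $1$-forms in the norm $(\|\D u\|_{\Phi'}^2+\|\delta_\Phi u\|_\Phi^2)^{1/2}$. By \eqref{eq:basic} this norm dominates $\|u\|_\Phi$. Since $\|\alpha\|_{\Phi'}$ is finite, the functional $\|\alpha-\D u\|_{\Phi'}^2+\|\delta_\Phi u\|_\Phi^2$ has a minimizer $u$ in the completion. Define $g$ and $v$ by the first two equations in \eqref{eq:system}. The third is the Euler equation. It is an elliptic system of second order for $u$, so all three forms are smooth. The norms on the left of \eqref{eq:two} are finite.

We claim that
\begin{equation}\label{eq:Dv}
\|\D v\|_\Phi\leq C\eps\|g\|_{\Phi'} .
\end{equation}
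Let $\eta\in\Ci_c(\Omega)$, $0\leq\eta\leq1$, and put $I=\|\D(\eta v)\|_\Phi$ and $I'=\|D\eta\wedge v\|_\Phi$. Test the Euler equation with $\D(\eta^2v)$. By Lemma \ref{lem:R} and \eqref{eq:basic} in degree zero,
\[
I^2-I'^2=\Re\big(\D v,\D(\eta^2v)\big)_\Phi=\Re\big(g,\D^2(\eta^2v)\big)_{\Phi'}\leq C\eps\|g\|_{\Phi'}(I+I').
\]
Thus $I\leq I'+C\eps\|g\|_{\Phi'}$. For fixed $s$ the functions $\vartheta(\nu\sigma)\eta_s$ have uniformly bounded gradients. So the inequality persists for $\eta=\eta_s$, with $I'$ finite. For this choice $I'\leq\|\sigma^{-1}D\sigma\wedge\eta_sv\|_\Phi\leq I/4$, by \eqref{eq:basic}. Letting $s\to0$ proves \eqref{eq:Dv}.

Since $\delta_{\Phi'}g=e^{-2(\Phi'-\Phi)}\D v$ and $\Phi'\geq\Phi$, we obtain from \eqref{eq:Dv} and \eqref{eq:basic}
\[
\|v\|_\Phi+\|\delta_{\Phi'}g\|_{\Phi'}\leq C\eps\|g\|_{\Phi'},\qquad\|u\|_\Phi+\|\D u\|_\Phi\leq C\big(\|\alpha\|_\Phi+\|g\|_{\Phi'}\big).
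\]
Finally $\D g=\D\alpha-\D^2u$. By Lemma \ref{lem:R}, and \eqref{eq:basic} for the weight $\Phi'$,
\[
\|g\|_{\Phi'}\leq\|\D\alpha\|_{\Phi'}+C\eps\big(\|\alpha\|_\Phi+\|g\|_{\Phi'}\big).
\]
For small $\eps$ this gives \eqref{eq:two}.
\end{proof}

\section{Approximate complex structures}\label{sec:iter}

\begin{defn}
A \emph{model function of index $q$} is a real $t\in\Ci(\overline\B)$ such that $t(0)=0$, $|t|\leq1$, $dt\neq0$, the hypersurface $\{t=0\}$ is transversal to $\partial\B$, and $-t$ is $q$-positive.
\end{defn}

In this section $n\geq3$, $t$ is a model function of index $2$, and $\M$ is any weight sequence. We suppose that $|N(A)|\leq C_1h(Qt)$ on $\Omega$, and we shall correct $A$ on the side $t\geq0$. Fix $c_0>0$ so small that
\[
\varphi=c_0\big(\tfrac1{16}-|z|^2\big)-t
\]
is $2$-positive, and decrease $\eps_0$ so that $H(\varphi;\cdot)\geq0$ in degrees at most $2$. We have $\varphi(0)>0$, and $|z|\leq1/4$ on $\overline\Omega\cap\{\varphi\geq0\}$. Fix $\chi\in\Ci_c(\B)$, $0\leq\chi\leq1$, equal to $1$ for $|z|\leq1/2$, and put $l_0=2n+6$.

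Four constants will be chosen in this order: a large integer $K\geq l_0$, the number $\eps$ of Proposition \ref{prop:two}, a large integer $j_0$, and a small $\eps'>0$. They depend only on $t$. If $\|A\|_{C^{2K+1}}$ is small enough, Taylor's formula gives $|N(A)|\leq\eps't^{2K}$ on $\Omega$, and hence also $|N(A)|\leq t^K(C_1h(Qt))^{1/2}$. Taking $t_0$ small in Lemma \ref{lem:F}, we obtain a function $F=F(t)$ for which
\begin{equation}\label{eq:start}
\|A\|_{C^{2K+1}}\leq\eps',\qquad|N(A)|\leq\eps't^Ke^{-F}\quad\text{on }\Omega .
\end{equation}
Put $\Phi_0=-K\log\sigma+F$. For $j\geq j_0$ define
\begin{gather*}
\tau_j=\sum_{j_0\leq i<j}i^{-2},\qquad\xi_j=j^4(\varphi-4\tau_j)_+,\qquad w_j=\Phi_0+\xi_j,\\
\beta_j=(1+1/j)^4-1,\qquad\Theta_j=\kappa(\xi_j-j^2),\qquad\zeta_j=\vartheta(j^{-2}\xi_j-1).
\end{gather*}
The function $\zeta_j$ is $0$ where $\xi_j\leq2j^2$ and $1$ where $\xi_j\geq3j^2$. Also $\beta_j\leq15/j$ and
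\begin{equation}\label{eq:xi}
\xi_{j+1}=(1+\beta_j)(\xi_j-4j^2)_+ .
\end{equation}
At step $j$ we use the weights
\[
\Phi=\Phi_0+\Theta_j,\qquad\Phi'=\Phi_0+(1+\beta_j)\Theta_j,
\]
which are admissible by \eqref{eq:chain}.

We shall construct $A_j\in\Ci(\overline\B)$, starting from $A_{j_0}=A$, with $A_j-A$ supported in $\{t\geq0,\varphi\geq0\}$. Write $N_j=N(A_j)$ and, for $l\geq l_0$,
\[
\sa_j(l)=1+\|A_j\|_{H^l(\B)},\qquad\sn_j(l)^2=\sum_{|\gamma|\leq l-1}\int_{\Omega\cap\{\xi_j>0\}}e^{w_j/l}|\partial^\gamma N_j|^2 .
\]
The induction hypotheses are
\begin{gather}
\|A_j-A\|_{H^{l_0}(\B)}+\sup_\Omega\,(1+|\nabla F|)\sum_{|\gamma|\leq2}|\partial^\gamma(A_j-A)|\leq\tau_j,\label{eq:I1}\\
\|\chi N_j\|_{w_j}\leq1+\tau_j,\qquad\sn_j(l_0)\leq1.\label{eq:I2}
\end{gather}
For $j_0$ large and $\eps'$ small they imply $\|A_j\|_{C^2}\leq\eps_0$ and $\sa_j(l_0)\leq2$. At step $j$, the operators $D$ and $\D$ are those of $A_j$.

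Derivatives will be estimated on small balls. For $x\in\Omega$ with $\varphi(x)\geq0$ let $B$ be the ball with center $x$ and radius
\[
r=c\,t(x)\,j^{-4}\big(1+F(t(x))\big)^{-4},\qquad\text{and put}\quad\Gamma=r^{-1}e^{\beta_j\xi_j(x)} .
\]
By Lemma \ref{lem:F} we can fix $c$, depending only on $t$, so that $B\subset\Omega\cap\{|z|<1/2\}$ and the functions $\log t$, $F$, $\xi_j$ oscillate by at most $1$ on $B$. On $B$, the derivatives of order $i\geq1$ of $\log\sigma$, $\Phi_0$, $\Theta_j$ and $\zeta_j$ are $O(r^{-i})$.

Fix $l\geq l_0$. The sign $\lesssim$ denotes an inequality up to a factor $C\Gamma^a$. Here $a$ depends only on $n$ and $l$, while $C$ depends only on $t$, $K$, $l$ and a bound for $\|A_j\|_{H^{l-1}(\B)}$. We write $|f|_i$ for the $H^i$ norm on a concentric ball between $\frac12B$ and $B$. The ball shrinks by a fixed fraction each time an elliptic estimate is used. Sobolev's inequality and interpolation hold on these balls with $\lesssim$.

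The factors $C\Gamma^a$ will be absorbed by means of
\begin{equation}\label{eq:absorb}
C\Gamma^a\leq e^{w_j(x)/(8l)}\quad\text{whenever }\xi_j(x)\geq j^2 .
\end{equation}
Indeed, at such a point $w_j\geq j^2$ and $\Gamma\leq c^{-1}t^{-1}(1+w_j)^6e^{15w_j/j}$. Since $t^{-1}\leq e^{w_j/K}$, we can choose $K$ and then $j_0$ so that \eqref{eq:absorb} holds for $l=l_0$ and all $j\geq j_0$. By Lemma \ref{lem:F} we also have $t^{-1}=O(e^{\theta F})$ for every $\theta>0$. So for $l>l_0$, \eqref{eq:absorb} holds for all sufficiently large $j$, provided that the $A_j$ are bounded in $H^{l-1}$.

Assume \eqref{eq:I1} and \eqref{eq:I2}, and put $E=e^{-w_j(x)/l}$. If $|\gamma_1|+|\gamma_2|\leq i$, then
\begin{equation}\label{eq:product}
|\partial^{\gamma_1}f_1\,\partial^{\gamma_2}f_2|_0\lesssim|f_1|_{l-3}|f_2|_{|\gamma_2|}+|f_1|_{|\gamma_1|}|f_2|_{i-2},
\end{equation}
where terms with a negative index are omitted. In fact, if $|\gamma_1|\leq l-n-4$ we estimate the first factor in the supremum norm. Otherwise $|\gamma_2|+n+1\leq i-2$, and we do so with the second. From \eqref{eq:product}, the bound $|N_j|_0\lesssim e^{-w_j(x)}$ and interpolation we get
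\begin{equation}\label{eq:Nloc}
|N_j|_{l-1}\lesssim\sa_j(l),\qquad|N_j|_{l-2}\lesssim1,\qquad|N_j|_{l-3}\lesssim E .
\end{equation}

We can now check \eqref{eq:small} for $N_j$. Where $\xi_j\geq j^2$, it follows from the last inequality in \eqref{eq:Nloc} and from \eqref{eq:absorb}, with $l=l_0$ and $j_0$ large. Where $\xi_j<j^2$ we have $\Theta_j=0$, and by \eqref{eq:start} and \eqref{eq:I1} the left side of \eqref{eq:small} is at most $C(\eps'+\tau_j)$.

We apply Proposition \ref{prop:two} to $\alpha=\chi N_j$. We have $\|\alpha\|_\Phi\leq2$. By \eqref{eq:D2}, $\D\alpha=D\chi\wedge N_j$. On its support $A_j=A$, $\Phi'=\Phi_0$ and $t\leq C\sigma$, so $\|\D\alpha\|_{\Phi'}\leq1$ by \eqref{eq:start}. We obtain $u,v,g$ with
\begin{equation}\label{eq:uvg}
\|u\|_\Phi+\|v\|_\Phi+\|g\|_{\Phi'}\leq C,
\end{equation}
where $C$ does not depend on $j$. Define
\[
U_j=\zeta_ju,\qquad A_{j+1}=A_j-U_j,
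\]
with $U_j=0$ outside $\Omega$. By \eqref{eq:var}, on $\Omega$,
\begin{equation}\label{eq:new}
N_{j+1}=(1-\zeta_j)N_j+\zeta_jg-D\zeta_j\wedge u+\sum_kU_j^k\wedge\partial_kU_j .
\end{equation}
The next lemma shows that this step loses no derivatives.

\begin{lem}\label{lem:local}
If $\xi_j(x)\geq2j^2$, then
\[
|U_j|_{l-2}\lesssim E,\qquad|U_j|_l\lesssim|N_j|_{l-1}+\sa_j(l)E .
\]
If $\xi_j(x)\geq4j^2$, then $|N_{j+1}|_{l-1}\lesssim\sa_j(l)E$.
\end{lem}

\begin{proof}
Consider the form of mixed degree $\omega=e^{2\beta_j\Theta_j}g-v/\sigma$. Since $\Phi(x)\geq w_j(x)/2-1$, \eqref{eq:uvg} gives $|u|_0+|\omega|_0\lesssim E$. On $B$ we have $\alpha=N_j$ and $\D g=-\D^2u$. The principal part of $\delta_\Phi$ is $\sigma D^*$. So \eqref{eq:system} yields
\[
(D+D^*)u=N_j+R_1(u,\omega),\qquad(D+D^*)\omega=-e^{2\beta_j\Theta_j}\D^2u+R_2\,\omega .
\]
The entries of the matrices $R_1,R_2$ are affine in $A_j$, $\bar A_j$ and their first derivatives, with coefficients all of whose derivatives up to order $l$ are $\lesssim1$. Differentiate these equations $i-1$ times, apply \eqref{eq:garding} after a cutoff, and use \eqref{eq:product} and \eqref{eq:D2}. This gives
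\begin{align*}
|u|_i&\lesssim|N_j|_{i-1}+|(u,\omega)|_{i-1}+|A_j|_i\,|(u,\omega)|_{i-2},&&1\leq i\leq l,\\
|\omega|_i&\lesssim|\omega|_{i-1}+|N_j|_{l-3}|u|_i+|N_j|_i|u|_{i-2},&&1\leq i\leq l-1 .
\end{align*}
We use the two inequalities alternately, together with \eqref{eq:Nloc}. First we get $|(u,\omega)|_{l-2}\lesssim E$. Then we get, in turn,
\[
|u|_{l-1}\lesssim|N_j|_{l-2}+E\lesssim1,\qquad|\omega|_{l-1}\lesssim\sa_j(l)E,\qquad|u|_l\lesssim|N_j|_{l-1}+\sa_j(l)E\lesssim\sa_j(l).
\]
This proves the bounds for $U_j$. If $\xi_j(x)\geq4j^2$, then $\zeta_j=1$ on $B$. By \eqref{eq:new} and \eqref{eq:product}, $|N_{j+1}|_{l-1}\lesssim|\omega|_{l-1}+|u|_{l-2}|u|_l\lesssim\sa_j(l)E$.
\end{proof}

For fixed $j$ we have $\Gamma=O(e^{\theta F})$ for every $\theta>0$. So the first bound of the lemma, taken for all $l$, shows that every derivative of $U_j$ is $O(t^\infty)$. Thus $A_{j+1}\in\Ci(\overline\B)$.

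Any set of centers is covered by balls $\frac12B$ for which the balls $\frac1{10}B$ are disjoint, so that $\sum r^{2n}\leq C$. Hence the $L^2$ norm of a function $f$ on that set is at most $C\sup r^{-n}|f|_0$. The last bound of the lemma now shows that $\sn_{j+1}(l)<\infty$ for every $l$. Moreover $|N_j|_{l-1}\lesssim e^{-w_j(x)/(2l)}\sn_j(l)$ if $\xi_j(x)\geq2j^2$, and $e^{w_{j+1}}\lesssim e^{w_j(x)}$ on $B$. So, whenever \eqref{eq:absorb} holds, the lemma gives
\begin{equation}\label{eq:rec}
\sn_{j+1}(l)+\|U_j\|_{H^l(\B)}\leq e^{-j^2/(4l)}\big(\sn_j(l)+\sa_j(l)\big).
\end{equation}
For $l=l_0$ it also gives, on the support of $U_j$ in $\Omega$,
\begin{equation}\label{eq:Usup}
e^{\beta_j\Theta_j}(1+|\nabla F|)\sum_{|\gamma|\leq2}|\partial^\gamma U_j|\leq e^{-w_j/(2l_0)}\leq e^{-j^2/l_0}e^{-F/(2l_0)} .
\end{equation}
If $j_0$ is large, these two inequalities prove \eqref{eq:I1} and the second part of \eqref{eq:I2} for $j+1$.

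For the first part of \eqref{eq:I2} we use \eqref{eq:new} and \eqref{eq:xi}. On the support of $1-\zeta_j$ we have $w_{j+1}\leq w_j$. On the support of $\zeta_j$ we have $w_{j+1}\leq\Phi'-j^2+1$. On the support of $D\zeta_j$ we have $w_{j+1}\leq\Phi-j^2+1$ and $|D\zeta_j|\leq Cj^2$. By \eqref{eq:Usup}, the $\Phi'$-norm of the quadratic term is at most $C\|u\|_\Phi$. Hence \eqref{eq:uvg} gives
\[
\|\chi N_{j+1}\|_{w_{j+1}}\leq\|\chi N_j\|_{w_j}+Cj^2e^{-j^2}\leq1+\tau_{j+1}.
\]

It remains to start the induction. For $j=j_0$, \eqref{eq:I1} is trivial, and \eqref{eq:start} gives $\|\chi N(A)\|_{w_{j_0}}\leq C(j_0)\eps'$. By interpolation, $|N(A)|_{l_0-1}\lesssim(\eps'e^{-\Phi_0(x)})^{1/l_0}$. Our choice of $K$ gives $\Gamma^a\leq C(j_0)e^{\Phi_0(x)/(4l_0)}$ at all centers. So $\sn_{j_0}(l_0)\leq C(j_0)(\eps')^{1/l_0}$, and \eqref{eq:I2} holds if $\eps'$ is small. The sequence $A_j$ is thus constructed.

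It is bounded in $H^{l_0}$. Suppose that it is bounded in $H^{l-1}$. Then \eqref{eq:rec} holds for large $j$, and it gives
\[
\sn_{j+1}(l)+\sa_{j+1}(l)\leq\big(1+e^{-j^2/(4l)}\big)\big(\sn_j(l)+\sa_j(l)\big).
\]
So the sequence is bounded in $H^l$, and $\sum\|U_j\|_{H^l}<\infty$. Hence $A_j$ converges in $\Ci(\overline\B)$ to some $A'$. We may assume that $4\tau_j<\varphi(0)/2$ for all $j$. Then $\xi_j\to\infty$ on $V=\{\varphi>\varphi(0)/2\}$, and \eqref{eq:I2} forces $N(A')=0$ on $V\cap\Omega$. By \eqref{eq:Usup}, $|A'-A|\leq Ce^{-F/(2l_0)}$. In view of Lemma \ref{lem:F}, the outcome is the following.

\begin{thm}\label{thm:correction}
Let $t$ be a model function of index $2$. There are an integer $l_1$, numbers $\eps_1,\theta>0$ and a neighborhood $V$ of the origin with the following property. Let $A\in\Ci(\overline\B)$ satisfy $\|A\|_{C^{l_1}}\leq\eps_1$, and suppose that $|N(A)|\leq C_1h(Qt)$ on $\Omega$ for some weight sequence and some $C_1,Q$. Then there is $A'\in\Ci(\overline\B)$, with $\|A'\|_{C^2}\leq\eps_0$, such that $A'-A$ is supported in $\{t\geq0,\ |z|\leq1/4\}$ and
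\[
\begin{cases}
N(A')=0&\text{on }V\cap\{t\geq0\},\\
|A'-A|\leq Ch(eQt)^\theta&\text{on }\Omega .
\end{cases}
\]
\end{thm}

\section{Boundary coordinates and CR structures}\label{sec:appl}

In the first three statements, $\V$ is a smooth almost complex structure near $p\in\R^{2n}$, with Nijenhuis tensor $N$, and $\Sigma$ is a smooth hypersurface through $p$ with closed sides $X^+$ and $X^-$.

\begin{lem}\label{lem:normal}
Suppose that $N(p)=0$ and that the Levi form of $X^+$ at $p$ has at least $q$ positive eigenvalues. There is a model function $t$ of index $q$ such that, for every $l$ and every $\eps>0$, some smooth chart centered at $p$ covers $\overline\B$ and gives $X^+=\{t\geq0\}$ and $\|A\|_{C^l}\leq\eps$ there.
\end{lem}

\begin{proof}
Take coordinates with $A(0)=0$. Since $N(0)=0$, the linear part of $A^k$ is $\bar\partial$-closed, so it equals $\bar\partial P_k$ for a homogeneous quadratic polynomial $P_k$. In the coordinates $z_k-P_k$ we have $A=O(|z|^2)$. After a holomorphic change of coordinates, $X^+$ is given by $\rho+O(|z_n||z|+|z|^3)\geq0$, where
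\[
\rho=-2\Re z_n-\sum_{j<n}\lambda_j|z_j|^2,\qquad\lambda_1=\dots=\lambda_q=1,\quad|\lambda_j|\leq1/n\ \text{ for }j>q .
\]
Pull back by $(z',z_n)\mapsto(\lambda z',\lambda^2z_n)$ and divide the defining function by $\lambda^2$. As $\lambda\to0$, the new $A$ tends to $0$ and the new defining function $\rho_\lambda$ tends to $\rho$, in $\Ci$. The change $z_n\mapsto z_n-(\rho_\lambda-\rho)/2$ tends to the identity and turns the defining function into $\rho$. The complex Hessian of $-\rho+\rho^2/2$ at $0$ has eigenvalues $\lambda_1,\dots,\lambda_{n-1},1$, and any $n-q$ of them have positive sum. A last dilation, by a small fixed $R$, gives the lemma with $t(z)=(\rho-\rho^2/2)(Rz)/(3R)$.
\end{proof}

\begin{cor}\label{cor:side}
Suppose that $N$ vanishes to infinite order on $\Sigma$ and that the Levi form of $X^+$ at $p$ has at least two positive eigenvalues. Then near $p$ there is a smooth structure $\V'$ which equals $\V$ on $X^-$ and is integrable on $X^+$. If $\M$ has moderate growth and $N$ is $\M$-flat on $\Sigma$, then $\V$ and $\V'$ have frames whose difference is $\M$-flat on $X^-$.
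\end{cor}

\begin{proof}
Combine Lemma \ref{lem:normal}, Theorem \ref{thm:correction}, Remark \ref{rmk:flat} and \eqref{eq:h}.
\end{proof}

At a strictly pseudoconvex point this corollary does not apply to the outer side. There we construct approximate first integrals directly. The use of shrinking pseudoconvex neighborhoods to obtain ultradifferentiable solutions is borrowed from J. Chaumat and A.-M. Chollet \cite{CC}.

\begin{prop}\label{prop:convex}
Let $\M$ have moderate growth. Suppose that $N$ is $\M$-flat on $X^+$ and that the Levi form of $X^+$ at $p$ is positive definite. Then there are smooth functions $Z_1,\dots,Z_n$ near $p$, with independent differentials, such that every $L_jZ_k$ is $\M$-flat on $X^+$.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:normal} with $q=n-1$. For $\nu\geq1$ put $s_\nu=2^{-\nu}$, and define $\Omega_\nu$ and $\sigma_\nu$ as in Section \ref{sec:est}, with $t+s_\nu$ in place of $t$. For scalar $i$-forms put
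\[
\|f\|_\nu^2=\int_{\Omega_\nu}\sigma_\nu^{2K+i}|f|^2 .
\]
These norms decrease with $\nu$. Let $\delta$ be the formal adjoint of $D$. For a large fixed $K$, smooth $1$-forms of finite norm satisfy
\begin{equation}\label{eq:dual}
\|g\|_\nu\leq\tfrac14\big(\|Dg\|_\nu+\|\delta g\|_\nu\big).
\end{equation}
To see this, let $\star$ be the conjugate-linear map with $f\wedge\star g=\langle f,g\rangle\,d\bar z_1\wedge\dots\wedge d\bar z_n$. Then $g\mapsto\sigma_\nu^{2K+i}\star g$ is an isometry from $i$-forms to $(n-i)$-forms with the norm $\|\cdot\|_\Phi$, where $\Phi=-(K+n/2)\log\sigma_\nu$. Up to signs and uniformly bounded operators, it carries $\delta$ to $D$ and $D$ to $\delta_\Phi$. So \eqref{eq:dual} follows from Proposition \ref{prop:basic} in degree $n-1$.

Put $\eta_\nu=\sup_{\Omega_\nu}|N|$ and $\eta_0=\sup|A|$. Applying \eqref{eq:garding} to $\sigma_\nu^{K+1}f$, as in Lemma \ref{lem:R}, we get for functions $f$
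\begin{equation}\label{eq:D2f}
\|D^2f\|_\nu\leq C\eta_\nu\big(\|f\|_\nu+\|Df\|_\nu\big).
\end{equation}
Let $T_\nu$ be the maximal closed extension of $D$ on functions, for the norms $\|\cdot\|_\nu$. Let $\Box_\nu$ be $T_\nu$ followed by its Hilbert space adjoint, and let $\Pi_\nu$ be the spectral projection of $\Box_\nu$ for the interval $[0,1]$. Fix $k$ and define
\[
f_0=z_k,\qquad f_\nu=\Pi_\nu\big(f_{\nu-1}|_{\Omega_\nu}\big).
\]
The spectral theorem gives, for all $l\geq0$,
\[
\|\Box_\nu^lf_\nu\|_\nu\leq C,\qquad\|\delta Df_\nu\|_\nu\leq\|Df_\nu\|_\nu\leq C,\qquad\|f_\nu-f_{\nu-1}\|_\nu\leq\|Df_{\nu-1}\|_\nu .
\]
In particular $f_\nu$ is smooth. From \eqref{eq:dual} and \eqref{eq:D2f} we obtain $\|Df_\nu\|_\nu\leq C\eta_\nu$, and so $\|f_\nu-f_{\nu-1}\|_\nu\leq C\eta_{\nu-1}$.

Let $G_\nu=\{t\geq-s_\nu/2,\ |z|\leq1/2\}$. Interior estimates for the powers of the elliptic operator $\Box_\nu$ bound each derivative of $f_\nu$ by a power of $1/s_\nu$, on a $cs_\nu$-neighborhood of $G_\nu$. By interpolation,
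\begin{equation}\label{eq:tele}
\|f_\nu-f_{\nu-1}\|_{C^l(G_\nu)}+\sup_{G_\nu}|Df_{\nu-1}|\leq C_ls_\nu^{-a_l}\eta_{\nu-1}^{1/2},
\end{equation}
where $C_l$ involves only finitely many derivatives of $A$. Since $\eta_\nu\leq Ch(Qs_\nu)$, the series
\[
Z_k=f_0+\sum_{\nu\geq1}\big(1-\vartheta(-4t/s_\nu)\big)(f_\nu-f_{\nu-1})
\]
converges in $\Ci$ for $|z|\leq1/2$. On $t\geq0$ its sum is $\lim f_\nu$, so $DZ_k=0$ there. Where $s_\nu/4\leq-t\leq s_\nu/2$, it equals $f_{\nu-1}$ plus its $\nu$-th term. So $DZ_k$ is $\M$-flat on $X^+$, by \eqref{eq:tele} and \eqref{eq:h}. Finally, Taylor's formula gives $\eta_\nu\leq C_l\|A\|_{C^{l+1}}s_\nu^l$ if $\|A\|_{C^{l+1}}\leq1$. If the chart is chosen with $A$ small in a high enough norm, then $Z_k-z_k$ is small in $C^1$, and the differentials are independent.
\end{proof}

We can now solve \eqref{eq:problem}.

\begin{thm}\label{thm:NN}
Let $\V$ be an integrable almost complex structure, smooth up to the boundary, near the origin in $X=\{(x,s)\in\R^{2n-1}\times\R:s\leq0\}$, where $n\geq2$. Suppose that the Levi form of $X$ at the origin has at least two negative eigenvalues, or is positive definite. Then \eqref{eq:problem} has a solution near the origin that is smooth up to the boundary. If $\M$ has moderate growth and $\V$ has a frame of class $\Cm$ on $X$, then it has a solution of class $\Cm$ on $X$.
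\end{thm}

\begin{proof}
Consider first the class $\Cm$. Extend the frame $L_1,\dots,L_n$ by Lemma \ref{lem:trunc}. The coefficients of $[L_i,L_j]\wedge L_1\wedge\dots\wedge L_n$ are of class $\Cm$ along $X$ and vanish on $X$. By Remark \ref{rmk:flat}, $N$ is $\M$-flat on $X$.

If there are two negative eigenvalues, apply Corollary \ref{cor:side} with $X^-=X$. The structure $\V'$ is integrable in a full neighborhood of the origin, so by \cite{NN} it has smooth holomorphic coordinates $Z_k$. The functions $L_jZ_k$ are then $\M$-flat on $X$. In the positive definite case, Proposition \ref{prop:convex} with $X^+=X$ provides functions with the same property. In both cases Proposition \ref{prop:reg}, with $S=X$, shows that $Z_k|_X$ is of class $\Cm$.

In the smooth case with two negative eigenvalues, use any smooth extension and the first part of Corollary \ref{cor:side}. The smooth positive definite case is the theorem of \cite{HJ,Ca88}.
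\end{proof}

The number two cannot be lowered, even in a quasianalytic class. We follow the idea of Hill \cite{Hi}, which is to build the structure from a $\bar\partial$-closed form that is not exact.

\begin{prop}\label{prop:example}
Let $n\geq3$ and let $\M$ be a weight sequence. There is an integrable structure of class $\Cm$ on one side of a real-analytic hypersurface, whose Levi form at a point $p$ is nondegenerate with exactly one negative eigenvalue, and for which \eqref{eq:problem} has no smooth solution near $p$.
\end{prop}

\begin{proof}
Let $B_0=\{|z_1|^2+|z_2|^2<\Re z_2\}\subset\C^2$, and near $p=0$ let
\[
X=\Big\{\Re z_2-|z_1|^2-|z_2|^2+\sum_{j\geq3}|z_j|^2\leq0\Big\}.
\]
The projection of $X$ to $\C^2$ misses $B_0$. For $\nu\geq1$ let $\alpha_\nu$ be the Bochner-Martinelli $(0,1)$-form in $\C^2$ with pole $p_\nu=(0,2^{-\nu})\in B_0$, so that the coefficient of $\bar\partial\alpha_\nu$ is the Dirac mass at $p_\nu$. It is real-analytic off $p_\nu$. By c), the quotients $|\partial^\gamma\alpha_\nu|/(\gamma!\,m_{|\gamma|})$ are bounded, uniformly in $\gamma$, on the complement of $B_0$ in the unit ball. So $\alpha=\sum c_\nu\alpha_\nu$ is of class $\Cm$ there if the $c_\nu>0$ are small enough. We also take $\sum c_\nu<\infty$. Put $A^3=\alpha$ and $A^k=0$ for $k\neq3$. Then $N(A)=0$ on $X$, and for small $c_\nu$ the Levi form has the stated signature.

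Suppose that $Z$ solves \eqref{eq:problem}. It identifies $X$ near $0$ with one side of a smooth hypersurface in $\C^n$ that has a negative Levi eigenvalue. By Levi's extension theorem, holomorphic functions on this side extend to a neighborhood of $Z(0)$. Since $\partial_3$ commutes with the $L_j$, this applies to the functions $\partial_3Z_k$, which do not all vanish at $0$. Straightening the holomorphic vector field with these components, we find a smooth $f$ on $X$ near $0$ with $Df=0$ and $\partial_3f=1$. So $u=-f(z_1,z_2,0)$ solves $\bar\partial u=\alpha$ outside $B_0$, near $0$.

Extend $u$ smoothly. Near $0$ the locally integrable form $\alpha-\bar\partial u$ is supported in $\overline{B_0}$. Test its $\bar\partial$ against $\chi e^{-\lambda z_2}$, where $\chi\geq0$ is a cutoff equal to $1$ near $0$. On $\overline{B_0}\cap\operatorname{supp}d\chi$ we have $\Re z_2\geq c>0$, and therefore
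\[
\sum_\nu c_\nu\chi(p_\nu)e^{-\lambda2^{-\nu}}=O(e^{-c\lambda}),\qquad\lambda\to+\infty .
\]
This is impossible, since no term is negative and $2^{-\nu}<c$ for large $\nu$.
\end{proof}

We turn to CR structures. Let $Y$ be a manifold of dimension $2n-1$, with a CR structure locally spanned by $X_1,\dots,X_{n-1}$. Thus these fields and their conjugates are independent, and $[X_i,X_j]=\sum c_{ij}^kX_k$. Let $T$ be a real vector field transversal to them. Locally we take it to be a coordinate field. On $Y\times\R$ consider
\[
L=\frac{\partial}{\partial s}+iT .
\]
For a function $a$ on $Y$ let $\tilde a$ be an approximate solution of $L$ with initial datum $a$, that is, a smooth function with Taylor series $e^{-isT}a$ at $s=0$. It exists by Borel's lemma. If the $X_j$ are of class $\Cm$, then so are the $c_{ij}^k$, and we use Lemma \ref{lem:trunc} instead. Let $\tilde X_j$ be obtained by extending the coefficients of $X_j$ in this way. Near $s=0$ the fields $\tilde X_1,\dots,\tilde X_{n-1},L$ span an almost complex structure $\tilde\V$ that induces the given CR structure. The map $e^{-isT}$ is multiplicative and commutes with the coordinate derivatives. Hence
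\begin{equation}\label{eq:brackets}
[L,\tilde X_j]\quad\text{and}\quad[\tilde X_i,\tilde X_j]-\sum_k\tilde c_{ij}^k\tilde X_k
\end{equation}
vanish to infinite order on $\Sigma=\{s=0\}$. The two sides of $\Sigma$ have opposite Levi forms, and they are exchanged when $T$ is replaced by $-T$.

\begin{thm}\label{thm:CR}
Let $\M$ have moderate growth, and consider a CR structure of hypersurface type and of class $\Cm$ near $p\in\R^{2n-1}$, where $n\geq3$. Suppose that its Levi form at $p$ is definite, or has at least two positive and two negative eigenvalues. Then a neighborhood of $p$ has a CR embedding into $\C^n$ of class $\Cm$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:trunc} and Remark \ref{rmk:flat}, the fields \eqref{eq:brackets} are $\M$-flat on $\Sigma$. So the Nijenhuis tensor of $\tilde\V$ is $\M$-flat on $\Sigma$. In the indefinite case, apply Corollary \ref{cor:side} to one side and then to the other, and take holomorphic coordinates for the resulting integrable structure. In the definite case, apply Corollary \ref{cor:side} to the pseudoconvex side, and then apply Proposition \ref{prop:convex}. Either way we obtain smooth functions $Z_1,\dots,Z_n$, with independent differentials, such that $\tilde X_jZ_k$ and $LZ_k$ are $\M$-flat on $\Sigma$. Their restrictions to $\Sigma$ define a CR embedding. It is of class $\Cm$ by Proposition \ref{prop:reg}, with $S=\Sigma$.
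\end{proof}

For one-sided extension no hypothesis on the remaining eigenvalues is needed. The local extensions can be assembled by Grauert's method of bumps.

\begin{thm}\label{thm:extension}
Let $Y$ be a smooth CR manifold of hypersurface type, co-oriented so that its Levi form has at least two positive eigenvalues at every point. For every open $U\Subset Y$ there is a smooth integrable almost complex structure on $U\times[0,1)$ which induces on $U\times\{0\}$ the given CR structure, with the given sign of the Levi form.
\end{thm}

\begin{proof}
Choose $T$ globally, so that $\{s\geq0\}$ has the given Levi form. The Taylor series of $\tilde X_j$ is $e^{-is\operatorname{ad}T}X_j$, so the local structures $\tilde\V$ agree to infinite order on $\Sigma$. Write them as graphs over the bundle spanned by the $X_j$ and $L$, and patch them by a partition of unity. We get a structure near $\Sigma$ whose Nijenhuis tensor vanishes to infinite order on $\Sigma$.

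By Lemma \ref{lem:normal} there are finitely many charts in which $\|A\|_{C^{l_1}}\leq\eps_1/2$, and open sets $U_i\subset Y$ covering $\overline U$, such that $U_i\times\{0\}$ is relatively compact in the set $V$ of Theorem \ref{thm:correction} for the $i$-th chart. Choose $\chi_i\in\Ci_c(U_i)$ with $0\leq\chi_i\leq1$ and $\sum\chi_i>0$ on $\overline U$.

Apply Theorem \ref{thm:correction} in the first chart, and multiply the correction by $1-\vartheta(s/r)$. The correction is flat on $\Sigma$, so the product tends to $0$ in $\Ci$ as $r\to0$. For small $r$ the new structure is integrable on $U_1\times[0,r]$. Pull it back by $(x,s)\mapsto(x,s+r_1\chi_1(x))$, where $0<r_1\ll r$. The result is integrable on $\{-r_1\chi_1\leq s\leq0\}$, and its Nijenhuis tensor again vanishes to infinite order on $\Sigma$. It is as close to the original structure as we please in any fixed $C^l$ norm. So we can repeat the procedure in each of the other charts. The corrections never change the structure on $s\leq0$. We end with a structure that is integrable on $\{-\sum r_i\chi_i\leq s\leq0\}$, and the lower boundary of this set carries the original CR structure.
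\end{proof}

\begin{cor}
A smooth pseudoconvex CR manifold of hypersurface type is locally embeddable at every point where its Levi form has rank at least two, whatever the dimension of the Levi kernel.
\end{cor}

\begin{proof}
By Theorem \ref{thm:extension} it is locally the pseudoconvex boundary of an integrable structure. By \cite{Ca88}, a smooth integrable structure whose boundary is pseudoconvex near a point has holomorphic coordinates there, smooth up to the boundary.
\end{proof}

\end{document}
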